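\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\HH}{H}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Fp{\mathbb{F}_p}
\newcommand\K{\mathbb{K}}
\newcommand\Lie{\mathfrak{L}}
\newcommand\oG{\overline{G}}

\title{The abelianizations of the higher level subgroups of the mapping class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

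\begin{abstract}
For a fixed surface of genus $g \geq 3$ with one boundary component, we prove that the rank of the abelianization of the $k$th term of the mod $p$ Johnson filtration grows doubly exponentially in $k$. The lower bound holds for every finite-index subgroup of that term, and it also holds for the classical Johnson filtration. It follows that the mapping class group has at least $\exp\exp((\log N)^{\beta})$ subgroups of index at most $N$, for some $\beta>0$ and all large $N$.
\end{abstract}

\section{Introduction}

Write $\Mod_{g,n}$ for the mapping class group of a compact oriented surface $\Sigma_{g,n}$ of genus $g$ with $n$ boundary components; we drop $n$ when it is $0$. Its {\em level $L$ subgroup} $\Mod_{g,n}(L)$ is the kernel of the action on $\HH_1(\Sigma_{g,n};\Z/L\Z)$. For $g \geq 3$ and $n \leq 1$, this subgroup has finite abelianization by a theorem of Hain \cite{Hain}. For odd $L$ the abelianization was determined by Perron \cite{Perron}, Putman \cite{Putman}, and Sato \cite{Sato}. When $n=1$ it is an extension
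$$0 \longrightarrow \wedge^3 \HH_1(\Sigma_{g,1};\Z/L\Z) \longrightarrow \HH_1(\Mod_{g,1}(L);\Z) \longrightarrow \mathfrak{sp}_{2g}(\Z/L\Z) \longrightarrow 0.$$

Behind these calculations lies a broader question: do the finite-index subgroups of the mapping class group have small abelianizations, as those of $\Sp_{2g}(\Z)$ do? For $\Sp_{2g}(\Z)$ with $g \geq 2$, smallness takes several precise forms.
\begin{itemize}
\item A subgroup of index $N$ is generated by $O(\log N)$ elements \cite{LubotzkySlutsky}.
\item There are at most $N^{O(\log N/\log\log N)}$ subgroups of index at most $N$ \cite{BMS,Lubotzky}.
\item Every finite-index subgroup contains a $3$-generated finite-index subgroup \cite{SV}.
\end{itemize}
We show that all three statements fail for $\Mod_{g,1}$, and that the failure is visible in the abelianizations of a natural family of congruence subgroups.

That family is defined as follows. Let $p$ be a prime or $0$, and let $\K$ be $\Fp$ or $\Q$ accordingly. For a group $Q$, let $I(Q)$ be the augmentation ideal of $\K[Q]$ and put
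$$D_k(Q) = \{x \in Q \mid x-1 \in I(Q)^k\}.$$
For prime $p$ this is the Zassenhaus filtration. Let $F = \pi_1(\Sigma_{g,1})$, with basepoint on the boundary, and define
$$\Mod_{g,1}(p,k) = \ker\bigl(\Mod_{g,1} \longrightarrow \Aut(F/D_{k+1}(F))\bigr).$$
For prime $p$, these groups have finite index and $\Mod_{g,1}(p,1) = \Mod_{g,1}(p)$. They form the {\em mod $p$ Johnson filtration} of Perron \cite{Perron} and Cooper \cite{Cooper}. For $p=0$ they form the classical Johnson filtration \cite{JohnsonSurvey}, whose first term is the Torelli group.

{\em Throughout the paper we assume that $g \geq 2$, and that $g \geq 3$ if $p=0$.} Here is the main result; its proof is completed in \S\ref{section:abel}.

\begin{theorem}[{$\HH_1$ of higher level subgroups}]
\label{theorem:main}
There is a constant $\lambda = \lambda(g,p) > 1$ with the following property. For all sufficiently large $k$, every finite-index subgroup $\Gamma$ of $\Mod_{g,1}(p,k)$ satisfies
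$$\dim_{\K} \HH_1(\Gamma;\K) \geq \exp(\lambda^k).$$
\end{theorem}

The subgroup $\Gamma$ need not be a congruence subgroup. So for every $d$, there is a finite-index subgroup of $\Mod_{g,1}$ that contains no $d$-generated subgroup of finite index.

\begin{remark}
For prime $p$, the index of $\Mod_{g,1}(p,k)$ is at most $p^{(2g)^{k+2}}$. By Schreier's bound, the dimension of $\HH_1(\Mod_{g,1}(p,k);\Fp)$ is at most doubly exponential in $k$. Thus only the constant $\lambda$ in Theorem \ref{theorem:main} can be improved. By comparison, the abelian quotient $\Mod_{g,1}(p,k)/\Mod_{g,1}(p,2k)$ supplied by the Johnson homomorphisms has rank at most exponential in $k$.
\end{remark}

\begin{remark}
For $p=0$ the dimension is allowed to be infinite. The finiteness theorems of Ershov--He \cite{ErshovHe} and Church--Ershov--Putman \cite{CEP} concern the opposite regime, in which $g$ is large relative to $k$.
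\end{remark}

Expressed in terms of the index, the proof gives the following.

\begin{corollary}[{Homology growth and subgroup growth}]
\label{corollary:growth}
Let $p$ be prime. There is a constant $\beta = \beta(g,p) > 0$ with the following property. Let $E$ be either $\Mod_{g,n}$ with $n \geq 1$, or any group containing $\pi_1(\Sigma_g)$ as a normal subgroup. Then for all sufficiently large $N$:
\begin{enumerate}
\item some normal subgroup $\Gamma$ of $E$ of index at most $N$ has $\dim \HH_1(\Gamma;\Fp) \geq \exp((\log N)^{\beta})$;
\item $E$ has at least $\exp\exp((\log N)^{\beta})$ subgroups of index at most $N$.
\end{enumerate}
\end{corollary}

The bound in (1) exceeds every power of $\log N$, and the bound in (2) exceeds $N^{(\log N)^c}$ for every $c$. All the subgroups that we construct are congruence subgroups. In genus $2$ more was already known, since $\Mod_2$ virtually surjects onto a nonabelian free group \cite{Korkmaz}.

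We next explain where the homology classes come from. Put $\pi = \pi_1(\Sigma_g)$ and let $G$ be the mapping class group of $\Sigma_g$ with one marked point. This is a quotient of $\Mod_{g,1}$, and it sits in the Birman exact sequence
$$1 \longrightarrow \pi \longrightarrow G \longrightarrow \Mod_g \longrightarrow 1.$$
We show that this sequence becomes a direct product over a finite-index subgroup of $\Mod_g$ once $\pi$ is replaced by a suitable quotient, and that this quotient can be taken to be very large. A pro-$p$ group is {\em Golod--Shafarevich} if it has a presentation with $d < \infty$ generators and a set $R$ of relators such that
$$1 - dt + \sum_{r \in R} t^{\deg r} < 0$$
for some $0<t<1$. Here $\deg$ is the degree in the Zassenhaus filtration (see \cite{GS,Ershov}). We prove the following in \S\ref{section:split}.

\begin{theorem}[{Golod--Shafarevich quotients}]
\label{theorem:gs}
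Let $p$ be prime. There are a finite-index subgroup $\Lambda$ of $G$ containing $\pi$, a Golod--Shafarevich pro-$p$ group $B$, and a homomorphism $\psi : \Lambda \rightarrow B$ such that $\psi(\pi)$ is dense in $B$.
\end{theorem}

To split the sequence we impose relations on $\pi$, and we must know that they are few. This is the purpose of \S\ref{section:growth}. There we combine Morita's restriction \cite{Morita} on the images of the Johnson homomorphisms with finite generation, and conclude that the Johnson filtration of $\Mod_g$ has a strictly smaller exponential growth rate than the filtration $D_k(\pi)$. The last step, from few relations to large homology, is a Golod--Shafarevich count. Its model is the work of Ershov and Jaikin-Zapirain on finite-index subgroups of Golod--Shafarevich groups, in particular Jaikin-Zapirain's lower bound for their subgroup growth \cite[\S 3 and Appendix B]{Ershov}. We prove the version that we need, which covers all large $k$ and also $p=0$.

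\begin{remark}
The argument needs the normal subgroup $\pi$, and we do not know whether Theorem \ref{theorem:main} or Corollary \ref{corollary:growth} holds for the closed group $\Mod_g$. We also give no explicit values for $\lambda$ and $\beta$.
\end{remark}

\section{The Johnson filtration}
\label{section:johnson}

This section collects background and fixes notation. Our commutator convention is $[x,y] = xyx^{-1}y^{-1}$, and $\gamma_j(Q)$ is the lower central series of $Q$. If $Q$ is finitely generated, then $D_j(Q)/D_{j+1}(Q)$ is a finitely generated free $\Z/p\Z$-module, where $\Z/0\Z = \Z$. The words {\em rank} and {\em basis} refer to this structure. Put
$$\Lie(Q) = \bigoplus_{j \geq 1} \bigl(D_j(Q)/D_{j+1}(Q)\bigr) \otimes \K \quad \text{and} \quad \gr \K[Q] = \bigoplus_{j \geq 0} I(Q)^j/I(Q)^{j+1}.$$

\begin{theorem}[{Jennings, Lazard, Quillen; see \cite{Jennings,Quillen} and \cite[Chapters 11, 12]{DDMS}}]
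\label{theorem:quillen}
Let $Q$ be a finitely generated group.
\begin{enumerate}
\item If $p$ is prime, then $D_j(Q) = \prod_{ip^e \geq j} \gamma_i(Q)^{p^e}$. If $p=0$, then $D_j(Q)/\gamma_j(Q)$ is the torsion subgroup of $Q/\gamma_j(Q)$.
\item The map $x \mapsto x-1$ identifies $\Lie(Q)$ with the Lie subalgebra of $\gr \K[Q]$ generated by the elements of degree $1$, and $\gr \K[Q]$ is its enveloping algebra. For prime $p$, both statements are meant in the sense of restricted Lie algebras.
\end{enumerate}
\end{theorem}

If $\Lie(Q)$ has dimension $q_j$ in degree $j$, then by the Poincar\'e--Birkhoff--Witt theorem the Hilbert series of $\gr \K[Q]$ is
\begin{equation}
\label{eq:pbw}
\prod_{j \geq 1} \Bigl(\frac{1-t^{pj}}{1-t^j}\Bigr)^{q_j} \quad (p \text{ prime}), \qquad \prod_{j \geq 1} \Bigl(\frac{1}{1-t^j}\Bigr)^{q_j} \quad (p=0).
\end{equation}
The same theorem shows that if $\Lie(Q)$ has finite dimension $d$, then
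\begin{equation}
\label{eq:poly}
\dim \K[Q]/I(Q)^m \leq m^d \qquad (m \geq 1).
\end{equation}
This applies when $Q$ is finite, and when $p=0$ and $Q$ is nilpotent.

We now turn to $\pi$. Abbreviate $A = \K[\pi]$, $I = I(\pi)$, and $D_j = D_j(\pi)$. Let $\Lie_j$ be the degree $j$ part of $\Lie(\pi)$ and put $c_j = \dim \Lie_j$. Fix a free basis $x_1,\ldots,x_{2g}$ of $F$ such that $\pi$ is the quotient of $F$ by the relator $\prod_{i=1}^g [x_{2i-1},x_{2i}]$. Let $a_i$ and $b_i$ be the degree $1$ classes of $x_{2i-1}$ and $x_{2i}$, and put $\omega = \sum_i [a_i,b_i]$.

\begin{theorem}[{Labute, \cite{Labute67,Labute70}}]
\label{theorem:labute}
The Lie ring $\bigoplus_j \gamma_j(\pi)/\gamma_{j+1}(\pi)$ is torsion-free, and it is the quotient of the free Lie ring on the $a_i$ and $b_i$ by the ideal generated by $\omega$. Moreover,
$$\gr A = \K\langle a_1,b_1,\ldots,a_g,b_g \rangle/(\omega).$$
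\end{theorem}

In particular $D_j = \gamma_j(\pi)$ when $p=0$. Together with Theorem \ref{theorem:quillen}(1), this shows for every $p$ that
\begin{equation}
\label{eq:onto}
\text{a surjection $Q \rightarrow \pi$ maps $D_j(Q)$ onto $D_j$.}
\end{equation}

Over any field, the relation $\omega = 0$ rewrites $b_g a_g$ in terms of lexicographically smaller words, and this rule has no overlaps. Hence the words that do not contain $b_g a_g$ form a basis of the algebra in Theorem \ref{theorem:labute}. Two facts follow. First, its Hilbert series is $1/(1-2gt+t^2)$. Second, {\em it has no nonzero central element of positive degree}. Indeed, since $g \geq 2$, multiplication by $a_1$ or $b_1$ on either side takes basis words to basis words. So the normal form of a central element commutes with $a_1$ and $b_1$ in the free algebra, and is therefore a scalar.

\begin{definition}
Let $Q$ be $F$ or $\pi$, and let $j \geq 1$. An automorphism $f$ of $Q$ has {\em depth at least $j$} if it acts trivially on $Q/D_{j+1}(Q)$.
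\end{definition}

Since $f(x)-x = (f(x)x^{-1}-1)x$, this holds if and only if the operator $f-1$ maps $\K[Q]$ into $I(Q)^{j+1}$. In that case the identity
\begin{equation}
\label{eq:leibniz}
(f-1)(uv) = (f-1)u \cdot v + u \cdot (f-1)v + (f-1)u \cdot (f-1)v
\end{equation}
shows that $f-1$ maps $I(Q)^s$ into $I(Q)^{s+j}$ for all $s \geq 1$.

\begin{lemma}
\label{lemma:depth}
Let $f$ and $f'$ have depths at least $i$ and $j$. Then $[f,f']$ has depth at least $i+j$, and if $p$ is prime then $f^p$ has depth at least $pi$. If $S$ is a group acting on $Q$ by automorphisms of depth at least $1$, then the elements of $D_j(S)$ act with depth at least $j$.
\end{lemma}
\begin{proof}
The first two claims follow from the operator identities
$$[f,f']-1 = \bigl((f-1)(f'-1)-(f'-1)(f-1)\bigr)f^{-1}f'^{-1} \quad \text{and} \quad f^p-1 = (f-1)^p.$$
The third holds because $I(S)^j$ maps $\K[Q]$ into $I(Q)^{j+1}$.
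\end{proof}

By the Dehn--Nielsen--Baer theorem (see \cite{FarbMargalit}), the group $G$ is the orientation-preserving subgroup of $\Aut(\pi)$, and $\pi < G$ is the group of inner automorphisms.

\begin{definition}
Let $G_j < G$ be the group of elements of depth at least $j$, and let $\oG_j$ be its image in $\Mod_g$. The $j$th {\em Johnson homomorphism} is
$$\tau_j : G_j \longrightarrow (D_{j+1}/D_{j+2})^{2g} \subset \Lie_{j+1}^{2g}, \qquad \tau_j(f) = \bigl(f(x_i)x_i^{-1}\bigr)_{1 \leq i \leq 2g}.$$
\end{definition}

Inside $\gr A$, the entries of $\tau_j(f)$ are the classes of $(f-1)x_i$ modulo $I^{j+2}$. It follows that $\tau_j$ is a homomorphism with kernel $G_{j+1}$.

\begin{lemma}
\label{lemma:inner}
We have $\pi \cap G_j = D_j$, and $\oG_j/\oG_{j+1}$ is a finitely generated free $\Z/p\Z$-module. If $h_j$ denotes its rank, then $G_j/G_{j+1}$ has rank $h_j + c_j$.
\end{lemma}
\begin{proof}
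Since $\pi < G_1$, Lemma \ref{lemma:depth} gives $D_j < G_j$. On $D_j/D_{j+1}$, the map $\tau_j$ takes brackets with the generators of $\gr A$. This is injective because $\gr A$ has no central elements of positive degree. Induction on $j$ now gives $\pi \cap G_j = D_j$, and we get an exact sequence
$$0 \longrightarrow D_j/D_{j+1} \longrightarrow G_j/G_{j+1} \longrightarrow \oG_j/\oG_{j+1} \longrightarrow 0.$$
It remains to see that $\oG_j/\oG_{j+1}$ is torsion-free when $p=0$. It embeds in the cokernel of the bracket map $D_j/D_{j+1} \rightarrow (D_{j+1}/D_{j+2})^{2g}$. For each prime $\ell$, the reduction mod $\ell$ of the Lie ring in Theorem \ref{theorem:labute} embeds in its enveloping algebra $\mathbb{F}_{\ell}\langle a_1,\ldots,b_g \rangle/(\omega)$, so it has trivial center. The bracket map is thus injective modulo every prime, and its cokernel is torsion-free.
\end{proof}

For the rest of the paper, fix for each $j \geq 1$ a set $X_j \subset G_j$ of $h_j$ elements that maps to a basis of $\oG_j/\oG_{j+1}$. We say that the elements of $X_j$ have {\em weight} $j$.

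Finally, the group $\oG_1$ is finitely generated. For prime $p$ it has finite index in $\Mod_g$. For $p=0$ it is the Torelli group, and we use the following theorem.

\begin{theorem}[{Johnson, \cite{JohnsonFinite}}]
\label{theorem:fg}
The Torelli subgroup of $\Mod_g$ is finitely generated for $g \geq 3$.
\end{theorem}

\section{The growth of the Johnson filtration}
\label{section:growth}

Let $\rho = g + \sqrt{g^2-1}$, so that $2g\rho = \rho^2+1$ and $1-2gt+t^2 = (1-\rho t)(1-\rho^{-1}t)$. We will show that $c_j$ has exponential growth rate $\rho$, while $h_j$ has a smaller one. Implied constants depend only on $g$ and $p$.

\begin{lemma}
\label{lemma:witt}
We have $c_j = \rho^j/j + O(\rho^{j/2})$.
\end{lemma}
\begin{proof}
Define $\ell_j$ by $\prod_j (1-t^j)^{\ell_j} = 1-2gt+t^2$. Taking logarithms gives $\sum_{d \mid j} d\,\ell_d = \rho^j + \rho^{-j}$, so $\ell_j = \rho^j/j + O(\rho^{j/2})$ by M\"obius inversion. Now compare with \eqref{eq:pbw}. If $p=0$, then $c_j = \ell_j$. If $p$ is prime, then $c_j - c_{j/p} = \ell_j$, where terms with nonintegral index are $0$. Hence $c_j = \ell_j + \ell_{j/p} + \ell_{j/p^2} + \cdots$, and the estimate follows.
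\end{proof}

The next lemma uses Morita's observation \cite{Morita} that the Johnson homomorphisms take values in derivations that annihilate $\omega$. What matters is the factor $j^2$ in the denominator.

\begin{lemma}
\label{lemma:summable}
We have $h_j = O(\rho^j/j^2)$. In particular, $\sum_j h_j \rho^{-j} < \infty$.
\end{lemma}
\begin{proof}
Let $f \in G_j$. By \eqref{eq:leibniz}, the operator $f-1$ induces a derivation of $\gr A$ of degree $j$, whose values on the generators are the entries of $\tau_j(f)$. Applying this derivation to $\omega = 0$, we see that $\tau_j(f)$ lies in the kernel of
$$\mu : \Lie_{j+1}^{2g} \longrightarrow \Lie_{j+2}, \qquad \mu(u_1,v_1,\ldots,u_g,v_g) = \sum_{i=1}^g \bigl([u_i,b_i] + [a_i,v_i]\bigr).$$
The image of $\mu$ is $[\Lie_1,\Lie_{j+1}]$. It therefore contains the degree $j+2$ part of the ordinary Lie subalgebra $\Lie'$ generated by $\Lie_1$. If $p=0$, then $\Lie' = \Lie(\pi)$ and $\mu$ is surjective. If $p$ is prime, then $\Lie(\pi)$ is spanned by the $p^e$th powers, for $e \geq 0$, of the elements of a homogeneous basis of $\Lie'$. The cokernel of $\mu$ then has dimension at most $\sum_{i \leq (j+2)/2} c_i = O(\rho^{j/2})$.

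Lemmas \ref{lemma:inner} and \ref{lemma:witt} now give
\begin{align*}
h_j &\leq 2g\,c_{j+1} - c_{j+2} - c_j + O(\rho^{j/2})\\
&= \rho^j \Bigl(\frac{\rho^2+1}{j+1} - \frac{\rho^2}{j+2} - \frac{1}{j}\Bigr) + O(\rho^{j/2})\\
&= \rho^j \Bigl(\frac{\rho^2}{(j+1)(j+2)} - \frac{1}{j(j+1)}\Bigr) + O(\rho^{j/2}). \qedhere
\end{align*}
\end{proof}

Finite generation of $\oG_1$ lets us push the convergence past $1/\rho$.

\begin{proposition}
\label{proposition:gap}
There exists $t$ with $1/\rho < t < 1$ such that $\sum_j h_j t^j < \infty$.
\end{proposition}
\begin{proof}
By Lemma \ref{lemma:summable}, we can fix $s \geq 1$ such that
\begin{equation}
\label{eq:tail}
\sum_{j \geq s} h_j \rho^{-j} < 1.
\end{equation}
For $m \geq s$, put $P_m = \oG_s/\oG_m$. This is a finite $p$-group if $p$ is prime, and a finitely generated nilpotent group if $p=0$.

\medskip\noindent
{\bf Step 1.} {\em The dimension of $\HH_1(P_m;\K)$ grows at most polynomially in $m$.}

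The group $Q = \oG_1/\oG_s$ is finitely generated and nilpotent, so it is finitely presented. Since $\oG_1$ is finitely generated, $\oG_s$ is the normal closure in $\oG_1$ of finitely many elements, say $e$ of them. Thus $\HH_1(P_m;\K)$ is generated by $e$ elements as a $\K[Q]$-module. Since $[\oG_1,\oG_j] < \oG_{j+1}$, this module is annihilated by $I(Q)^m$. By \eqref{eq:poly}, its dimension is at most $e\,m^d$, where $e$ and $d$ do not depend on $m$.

\medskip\noindent
{\bf Step 2.} {\em We choose a sparse set of generators.}

The kernel of the surjection $\HH_1(P_{m+1};\K) \rightarrow \HH_1(P_m;\K)$ is spanned by the image of $X_m$. Choose $Y_m \subset X_m$ mapping to a basis of this kernel. Then $Y_s \cup \cdots \cup Y_{m-1}$ maps to a basis of $\HH_1(P_m;\K)$. By Step 1, the series
$$y(z) = \sum_{j \geq s} |Y_j| z^j$$
converges for $|z|<1$, and $y(1/\rho) < 1$ by \eqref{eq:tail}. By continuity, there exists $z$ with $1/\rho < z < 1$ and $y(z) < 1$.

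Let $Y = \bigcup_{j \geq s} Y_j$, and let $\Phi < G_s$ be the group generated by $Y$. Put $\Phi_j = \Phi \cap G_j$, and let $\phi_j$ be the rank of $\Phi_j/\Phi_{j+1}$, which is a subgroup of $G_j/G_{j+1}$. The image of $\Phi/\Phi_m$ in the nilpotent group $P_m$ spans $\HH_1(P_m;\K)$. This image is therefore all of $P_m$ if $p$ is prime, and has finite index if $p=0$. Comparing orders in the first case and Hirsch lengths in the second, we get
\begin{equation}
\label{eq:compare}
\sum_{j=s}^{m-1} h_j \leq \sum_{j=s}^{m-1} \phi_j.
\end{equation}

\medskip\noindent
{\bf Step 3.} {\em We count words.}

Let $U_m$ be the image of $\K[\Phi]$ in $\End_{\K}(A/I^{m+1})$. For each $j$ with $s \leq j < m$, choose $\phi_j$ elements of $\Phi_j$ that map to a basis of $\Phi_j/\Phi_{j+1}$. As $f$ ranges over all the chosen elements, the operators $f-1 \in U_m$ are linearly independent. Indeed, suppose there is a nontrivial relation, and let $j$ be the smallest index that occurs in it. Apply the relation to $x_1,\ldots,x_{2g}$ and reduce modulo $I^{j+2}$. The result is a nontrivial relation among the vectors $\tau_j(f)$ for the chosen $f \in \Phi_j$, and these vectors are independent. So the right side of \eqref{eq:compare} is at most $\dim U_m$.

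On the other hand, $f-1$ is nilpotent in $U_m$ for $f \in Y$, so $f^{-1}$ is a polynomial in $f-1$. Hence $U_m$ is spanned by the products
$$(f_1-1)\cdots(f_q-1) \qquad (q \geq 0,\ f_1,\ldots,f_q \in Y).$$
If the weights of the $f_i$ sum to $w$, then this product maps $A$ into $I^{w+1}$ when $q \geq 1$. So it vanishes in $U_m$ when $w \geq m$. The sum of $z^w$ over all finite sequences in $Y$ is $1/(1-y(z))$. Therefore
$$\sum_{j=s}^{m-1} h_j \leq \dim U_m \leq \frac{z^{-m}}{1-y(z)}.$$
Any $t$ with $1/\rho < t < z$ has the required property.
\end{proof}

\section{Splitting the Birman exact sequence}
\label{section:split}

Fix $t$ as in Proposition \ref{proposition:gap}. Since $1/\rho < t < 1$, the number
$$\delta = 2gt - 1 - t^2$$
is positive. Put $\eta_k = \sum_{j \geq k} h_j t^j$, which tends to $0$. Choose $k_0 \geq 2$ such that
\begin{equation}
\label{eq:k0}
(2g+1)\eta_k + \eta_k^2 \leq \delta/2 \qquad \text{for all } k \geq k_0.
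\end{equation}

Fix $k \geq k_0$. List the elements of $\bigcup_{j \geq k} X_j$ as $f_1,f_2,\ldots$, with weights $d_1 \leq d_2 \leq \cdots$. For $m > k$, let $\nu(m)$ be the number of these elements of weight less than $m$. A {\em normal form} is a product
$$f_1^{e_1} f_2^{e_2} \cdots f_{\nu(m)}^{e_{\nu(m)}},$$
where $0 \leq e_{\alpha} < p$ if $p$ is prime and $e_{\alpha} \in \Z$ if $p=0$. Each element of $\oG_k/\oG_m$ is represented by exactly one normal form. If the element comes from $\oG_j$, then $e_{\alpha} = 0$ whenever $d_{\alpha} < j$.

\begin{definition}
Let $u \in G_k$ and $m>k$. Let $v$ be the normal form that represents the image of $u$ in $\oG_k/\oG_m$. A {\em remainder} of $u$ is an element $r_m(u) \in \pi$ such that $u \equiv v \cdot r_m(u)$ modulo $G_m$.
\end{definition}

By Lemma \ref{lemma:inner}, the remainder is unique modulo $D_m$, and $r_{m+1}(u) \equiv r_m(u)$ modulo $D_m$. If $u \in G_j$, we can take $r_m(u) \in D_j$. For $j \leq m$ this is automatic, since $v \in G_j$. For $j > m$ we take $r_m(u)=1$.

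We now define a family $R_m$ of elements of $\pi$, each with an assigned weight:
\begin{enumerate}
\item[(R1)] $f_{\alpha}(x_i)x_i^{-1}$, of weight $d_{\alpha}+1$, for all $\alpha$ and $1 \leq i \leq 2g$;
\item[(R2)] $r_m([f_{\alpha},f_{\alpha'}])$ and $r_m([f_{\alpha}^{-1},f_{\alpha'}])$, of weight $d_{\alpha}+d_{\alpha'}$, for all $\alpha < \alpha'$;
\item[(R3)] if $p$ is prime, $r_m(f_{\alpha}^p)$, of weight $pd_{\alpha}$, for all $\alpha$.
\end{enumerate}
Write $w(r)$ for the weight of a member $r$ of this family. By Lemma \ref{lemma:depth} and the previous paragraph, we may assume that $r \in D_{w(r)}$. The index set of the family and the weights do not depend on $m$, and \eqref{eq:k0} gives
\begin{equation}
\label{eq:few}
\sum_{r \in R_m} t^{w(r)} \leq 2g\eta_k + \eta_k^2 + \eta_k \leq \delta/2.
\end{equation}
Let $M_m$ be the normal closure in $\pi$ of $R_m \cup D_m$. Then $M_m < D_k$ and $M_m = M_{m+1}D_m$.

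\begin{lemma}
\label{lemma:split}
Put $\Lambda = \pi G_k$. For each $m>k$, the projection $\pi \rightarrow \pi/M_m$ extends to a homomorphism $\psi_m : \Lambda \rightarrow \pi/M_m$ with $\psi_m(G_m) = 1$ and $\psi_m(G_k) = D_k/M_m$. These homomorphisms are compatible with the projections $\pi/M_{m+1} \rightarrow \pi/M_m$.
\end{lemma}
\begin{proof}
The group $G_k$ is generated by $D_k$, the $f_{\alpha}$, and $G_m$. Let $f$ be one of the $f_{\alpha}$ or an element of $G_m$. By (R1) and the inclusion $D_m < M_m$, the composition of $f$ with the projection $\pi \rightarrow \pi/M_m$ equals that projection. So $f$ preserves $M_m$ and acts trivially on $\pi/M_m$. In particular, $M_m$ is normal in $\Lambda$.

Put $\Lambda_m = \Lambda/M_mG_m$. Since $\pi \cap M_mG_m = M_mD_m = M_m$, there is an exact sequence
$$1 \longrightarrow \pi/M_m \longrightarrow \Lambda_m \longrightarrow \oG_k/\oG_m \longrightarrow 1,$$
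and the images of the $f_{\alpha}$ centralize $\pi/M_m$.

For $1 \leq \alpha \leq \nu(m)+1$, let $S_{\alpha} \subset \Lambda_m$ be the image of the set of normal forms with $e_1 = \cdots = e_{\alpha-1} = 0$. We show by downward induction that $S_{\alpha}$ is the subgroup generated by $f_{\alpha},\ldots,f_{\nu(m)}$. For $\alpha = \nu(m)+1$, both are trivial.

Suppose the claim holds for $\alpha+1$, and let $\alpha' > \alpha$. By (R2), each of the commutators $[f_{\alpha}^{\pm 1},f_{\alpha'}]$ is equal in $\Lambda_m$ to its normal form. That normal form involves only elements of weight at least $d_{\alpha}+d_{\alpha'} > d_{\alpha}$, so it lies in $S_{\alpha+1}$. Thus $f_{\alpha}$ normalizes $S_{\alpha+1}$. If $p$ is prime, (R3) shows in the same way that $f_{\alpha}^p \in S_{\alpha+1}$. It follows that $S_{\alpha} = \langle f_{\alpha} \rangle S_{\alpha+1}$ is a subgroup, which completes the induction.

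By uniqueness of normal forms, $S_1$ maps isomorphically onto $\oG_k/\oG_m$. It also centralizes $\pi/M_m$, so
$$\Lambda_m = (\pi/M_m) \times S_1.$$
Let $\psi_m$ be the projection to the first factor. It kills $G_m$ and every $f_{\alpha}$, so $\psi_m(G_k) = D_k/M_m$. Finally, $\psi_m$ and the reduction of $\psi_{m+1}$ agree on $\pi$, on the $f_{\alpha}$, and on $G_{m+1}$, and these generate $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:gs}]
Since $p$ is prime, $\Lambda$ has finite index in $G$. Let $B = \varprojlim \pi/M_m$ and $\psi = \varprojlim \psi_m$. Then $\psi(\pi)$ is dense in $B$.

As $m \rightarrow \infty$, each member of the family $R_m$ converges in the pro-$p$ completion $\widehat{\pi} = \varprojlim \pi/D_m$. The group $B$ is the quotient of $\widehat{\pi}$ by the closed normal subgroup that these limits generate. By \eqref{eq:onto}, a limit of weight $w$ lifts to an element of degree at least $w$ in the free pro-$p$ group on $x_1,\ldots,x_{2g}$. These lifts and the surface relator, which has degree $2$, present $B$. This presentation satisfies the Golod--Shafarevich condition, since by \eqref{eq:few}
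\[1 - 2gt + t^2 + \sum_r t^{w(r)} \leq -\delta/2 < 0. \qedhere\]
\end{proof}

\section{The abelianization of $\boldsymbol{\Mod_{g,1}(p,k)}$}
\label{section:abel}

It remains to show that subgroups of $D_k/M_m$ have large abelianizations. We start with a version of the Golod--Shafarevich inequality for permutation modules.

\begin{lemma}
\label{lemma:fox}
Let $k \geq k_0$ and $m>k$, and let $\Delta$ be a subgroup of $\pi$ containing $M_m$. Let $V = \K[\Delta \backslash \pi]$, a right $A$-module. Put $v_n = \dim V/VI^n$ for $n \geq 1$, and $v_n = 0$ for $n \leq 0$. Then for $1 \leq n \leq m$,
$$\dim \HH_1(\Delta/M_m;\K) \geq 2g\,v_{n-1} - v_{n-2} - v_n - \sum_{r \in R_m} v_{n-w(r)}.$$
\end{lemma}
\begin{proof}
The numbers $v_n$ are finite because $V$ is cyclic. Put $Q = \pi/M_m$. The action of $\pi$ on $V$ factors through $Q$, and $\HH_1(\Delta/M_m;\K) = \HH_1(Q;V)$ by Shapiro's lemma. Tensoring $V$ with $0 \rightarrow I(Q) \rightarrow \K[Q] \rightarrow \K \rightarrow 0$ gives an exact sequence
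$$0 \longrightarrow \HH_1(\Delta/M_m;\K) \longrightarrow W \longrightarrow VI \longrightarrow 0, \qquad W = V \otimes_{\K[Q]} I(Q).$$

We describe $W$ using Fox calculus \cite{Fox}. For $u \in F$, let $\partial u = (\partial_1 u,\ldots,\partial_{2g}u)$ be the unique vector over $\K[F]$ with $u-1 = \sum_i (\partial_i u)(x_i-1)$. If $u \in D_w(F)$, then its entries lie in $I(F)^{w-1}$. The left $\K[Q]$-module $I(Q)$ has generators $x_i-1$ and relations $\partial u$, where $u$ ranges over a set of defining relators of $Q$. Hence
$$W = V^{2g} \Big/ \sum_u V \cdot \partial u.$$
As relators we take the surface relator, lifts of the members of $R_m$, and lifts of the elements of $D_m$. By \eqref{eq:onto}, we may take these to lie in $D_2(F)$, in $D_{w(r)}(F)$, and in $D_m(F)$ respectively.

Let $W_n$ be the quotient of $W$ by the image of $(VI^{n-1})^{2g}$. That image maps onto $VI^n$. So $\HH_1(\Delta/M_m;\K)$ surjects onto the kernel of the induced map $W_n \rightarrow VI/VI^n$, and
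$$\dim \HH_1(\Delta/M_m;\K) \geq \dim W_n - v_n.$$

Now $W_n$ is the quotient of $(V/VI^{n-1})^{2g}$, which has dimension $2g\,v_{n-1}$, by the images of the spaces $V \cdot \partial u$. Suppose that $u \in D_w(F)$. If $w \geq n$, the image of $V \cdot \partial u$ is zero. If $w<n$, then $VI^{n-w} \cdot \partial u$ maps to zero. In both cases the image has dimension at most $v_{n-w}$. The surface relator thus costs at most $v_{n-2}$, a member $r$ of $R_m$ costs at most $v_{n-w(r)}$, and the elements of $D_m$ cost nothing.
\end{proof}

Fix $\lambda$ with $1 < \lambda < \rho t$.

\begin{proposition}
\label{proposition:large}
The following holds for all sufficiently large $k$. Let $\Gamma$ be a subgroup of $G_k$. If $p$ is prime, assume that $\Gamma \cap \pi$ has finite index in $D_k$. If $p=0$, assume that $\Gamma$ contains $D_k$. Then for some $m$,
$$\dim \HH_1(\Gamma/(\Gamma \cap G_m);\K) \geq \exp(\lambda^k).$$
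\end{proposition}
\begin{proof}
Let $k \geq k_0$. By Lemma \ref{lemma:split}, we can write $\psi_m(\Gamma) = \Delta_m/M_m$, where the $\Delta_m$ form a decreasing sequence of groups between $\Gamma \cap \pi$ and $D_k$. Since $\Gamma \cap \pi$ has finite index in $D_k$, this sequence is eventually equal to a fixed group $\Delta$. If $p=0$, then $\Delta = D_k$. For all large $m$, the group $\Delta/M_m$ is a quotient of $\Gamma/(\Gamma \cap G_m)$. Let $h$ be the supremum of $\dim \HH_1(\Delta/M_m;\K)$ over these $m$. It suffices to prove that $h \geq \exp(\lambda^k)$, and we may assume that $h$ is finite.

Define $V$ and $v_n$ from $\Delta$ as in Lemma \ref{lemma:fox}. The series $\sigma = \sum_{n \geq 1} v_n t^n$ converges. Indeed, $V$ is finite-dimensional if $p$ is prime, and \eqref{eq:poly} applies to $\pi/D_k$ if $p=0$. For each $n \geq 1$, Lemma \ref{lemma:fox} applied with a large $m$ gives
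$$h \geq 2g\,v_{n-1} - v_{n-2} - v_n - \sum_r v_{n-w(r)}.$$
Multiply by $t^n$ and sum over $n \geq 1$. Using \eqref{eq:few}, we obtain
\begin{equation}
\label{eq:sum}
\frac{t}{1-t}\,h \geq \Bigl(2gt - t^2 - 1 - \sum_r t^{w(r)}\Bigr)\sigma \geq \frac{\delta}{2}\,\sigma.
\end{equation}

Since $\Delta < D_k$, the module $V$ surjects onto $\K[\pi/D_k]$. Hence $\sigma \geq \frac{t}{1-t}P(t)$, where $P$ is the Hilbert series of $\gr \K[\pi/D_k]$. The kernel of $A \rightarrow \K[\pi/D_k]$ lies in $I^k$, so $\Lie(\pi/D_k)$ agrees with $\Lie(\pi)$ in degrees less than $k$. Keeping only the factor with $j=k-1$ in \eqref{eq:pbw}, we deduce from \eqref{eq:sum} that
$$h \geq \frac{\delta}{2}\,P(t) \geq \frac{\delta}{2}\,(1+t^{k-1})^{c_{k-1}} \geq \frac{\delta}{2}\exp\Bigl(\frac{c_{k-1}t^{k-1}}{2}\Bigr).$$
By Lemma \ref{lemma:witt}, the quantity $c_{k-1}t^{k-1}$ is asymptotic to $(\rho t)^{k-1}/(k-1)$. As $\lambda < \rho t$, the right side exceeds $\exp(\lambda^k)$ once $k$ passes a threshold that does not depend on $\Gamma$.
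\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
The action of $\Mod_{g,1}$ on $F$ descends to $\pi$. This gives a surjection $\Mod_{g,1} \rightarrow G$ that takes $\Mod_{g,1}(p,k)$ into $G_k$. Let $\widetilde{\pi}$ be the preimage of $\pi$. It acts trivially on $\HH_1(\Sigma_g;\Z) = \HH_1(\Sigma_{g,1};\Z)$, so it acts on $F$ with depth at least $1$. Lemma \ref{lemma:depth} gives $D_k(\widetilde{\pi}) < \Mod_{g,1}(p,k)$. By \eqref{eq:onto}, the image of $\Mod_{g,1}(p,k)$ in $G_k$ therefore contains $D_k$.

Let $\Gamma$ have finite index in $\Mod_{g,1}(p,k)$. If $p$ is prime, then the image of $\Gamma$ in $G_k$ satisfies the hypothesis of Proposition \ref{proposition:large}, and the bound follows. If $p=0$, that proposition gives the bound for $\Mod_{g,1}(0,k)$ itself. This is enough, because $\HH_1(\Gamma;\Q) \rightarrow \HH_1(\Mod_{g,1}(0,k);\Q)$ is surjective.
\end{proof}

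\begin{proof}[Proof of Corollary \ref{corollary:growth}]
In each case there is a homomorphism $E \rightarrow \Aut(\pi)$ whose image contains $\pi$. For $\Mod_{g,n}$ it comes from capping the boundary components, and otherwise it comes from conjugation. Let $E_k$ be the preimage of $G_k$. This is a normal subgroup of $E$, and its image in $G_k$ contains $D_k$.

The group $\pi/D_{k+1}$ embeds in the units of $A/I^{k+1}$, so its order is at most $p^{(2g)^{k+1}}$. An automorphism of it is determined by the images of $2g$ generators. Allowing a factor of $2$ for orientation, we get
$$[E:E_k] \leq 2p^{(2g)^{k+2}}.$$

Fix $\beta$ with $0 < \beta < \log\lambda/\log(2g)$. Given a large $N$, let $k$ be maximal such that $2p^{(2g)^{k+2}+1} \leq N$. Then $\log N = O((2g)^k)$, so $\lambda^k \geq 2(\log N)^{\beta}$ when $N$ is large. By Proposition \ref{proposition:large}, there exists $m$ such that $E_k/E_m$ surjects onto $\Fp^{\,h}$ with
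$$h \geq \exp\bigl(2(\log N)^{\beta}\bigr).$$
This proves (1), with $\Gamma = E_k$. The preimages in $E_k$ of the hyperplanes of $\Fp^{\,h}$ are distinct subgroups of index at most $N$ in $E$, and each contains $E_m$. There are at least $2^{h-1}$ of them, which proves (2).
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BMS}
H. Bass, J. Milnor, and J.-P. Serre, Solution of the congruence subgroup problem for $SL_n$ ($n \geq 3$) and $Sp_{2n}$ ($n \geq 2$), Publ. Math. IH\'ES 33 (1967), 59--137.

\bibitem{CEP}
T. Church, M. Ershov, and A. Putman, On finite generation of the Johnson filtrations, J. Eur. Math. Soc. 24 (2022); arXiv:1711.04779.

\bibitem{Cooper}
J. Cooper, Two mod-$p$ Johnson filtrations, J. Topol. Anal. 7 (2015); arXiv:1402.4186.

\bibitem{DDMS}
J. Dixon, M. du Sautoy, A. Mann, and D. Segal, {\em Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem{Ershov}
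M. Ershov, Kazhdan quotients of Golod--Shafarevich groups, with appendices by M. Ershov and A. Jaikin-Zapirain, Proc. Lond. Math. Soc. 102 (2011); arXiv:0908.3734.

\bibitem{ErshovHe}
M. Ershov and S. He, On finiteness properties of the Johnson filtrations, Duke Math. J. 167 (2018), 1713--1759.

\bibitem{FarbMargalit}
B. Farb and D. Margalit, {\em A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{Fox}
R. H. Fox, Free differential calculus I, Ann. of Math. 57 (1953), 547--560.

\bibitem{GS}
E. S. Golod and I. R. Shafarevich, On the class field tower, Izv. Akad. Nauk SSSR Ser. Mat. 28 (1964), 261--272.

\bibitem{Hain}
R. Hain, Torelli groups and geometry of moduli spaces of curves, in {\em Current topics in complex algebraic geometry}, MSRI Publ. 28, Cambridge Univ. Press, 1995, 97--143.

\bibitem{Jennings}
S. A. Jennings, The group ring of a class of infinite nilpotent groups, Canad. J. Math. 7 (1955), 169--187.

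\bibitem{JohnsonFinite}
D. Johnson, The structure of the Torelli group I: A finite set of generators for $\mathcal{I}$, Ann. of Math. 118 (1983), 423--442.

\bibitem{JohnsonSurvey}
D. Johnson, A survey of the Torelli group, Contemp. Math. 20 (1983), 165--179.

\bibitem{Korkmaz}
M. Korkmaz, On cofinite subgroups of mapping class groups, Turkish J. Math. 27 (2003), 115--123.

\bibitem{Labute67}
J. Labute, Alg\`ebres de Lie et pro-$p$-groupes d\'efinis par une seule relation, Invent. Math. 4 (1967), 142--158.

\bibitem{Labute70}
J. Labute, On the descending central series of groups with a single defining relation, J. Algebra 14 (1970), 16--23.

\bibitem{Lubotzky}
A. Lubotzky, Subgroup growth and congruence subgroups, Invent. Math. 119 (1995), 267--295.

\bibitem{LubotzkySlutsky}
A. Lubotzky and R. Slutsky, On the asymptotic number of generators of high rank arithmetic lattices, Michigan Math. J. 72 (2022).

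\bibitem{Morita}
S. Morita, Abelian quotients of subgroups of the mapping class group of surfaces, Duke Math. J. 70 (1993), 699--726.

\bibitem{Perron}
B. Perron, Filtration de Johnson et groupe de Torelli modulo $p$, $p$ premier, C. R. Math. Acad. Sci. Paris 346 (2008), 667--670.

\bibitem{Putman}
A. Putman, The abelianization of the level $L$ mapping class group, arXiv:0803.0539.

\bibitem{Quillen}
D. Quillen, On the associated graded ring of a group ring, J. Algebra 10 (1968), 411--418.

\bibitem{Sato}
M. Sato, The abelianization of the level $d$ mapping class group, J. Topol. 3 (2010); arXiv:0804.4789.

\bibitem{SV}
R. Sharma and T. N. Venkataramana, Generations for arithmetic groups, Geom. Dedicata 114 (2005), 103--146.

\end{thebibliography}

\end{document}
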